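# Local and global boundary rigidity of contact sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a contact sub-Riemannian structure of dimension $n\ge5$ is determined near a strictly convex boundary point, up to a boundary-fixing isometry, by the distances between nearby boundary points. Both the distribution and the metric are recovered. No symmetry, analyticity or closeness to a model is assumed. Under a convex foliation condition, which holds for every compact domain in a Heisenberg group of these dimensions, the lens data determine the whole manifold.

## 1. Introduction

Let $M$ be a smooth manifold with boundary, of dimension $n=2m+1$. A *contact sub-Riemannian structure* on $M$ consists of a hyperplane field $\mathcal D$, locally the kernel of a $1$-form $\theta$ with $\theta\wedge(d\theta)^m\neq0$, and a smooth inner product $g$ on $\mathcal D$. In a local orthonormal frame $V_1,\dots,V_{2m}$ of $\mathcal D$, the admissible motions solve
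$$\dot z=\sum_j c_j(t)V_j(z).$$
These curves are called horizontal, and their length is $\int|c|\,dt$. The Hamiltonian
$$H(z,\xi)=\tfrac12\sum_j\xi(V_j)^2$$
determines $(\mathcal D,g)$. We write $\mathcal X$ for its Hamilton field and call the projected trajectories geodesics. Heisenberg groups are examples, as are strictly pseudoconvex CR manifolds with a chosen contact form.

Let $d_M(y,y')$ be the infimum of the lengths of horizontal curves in $M$ from $y$ to $y'$. The boundary rigidity problem asks whether $d_M|_{\partial M\times\partial M}$ determines $(\mathcal D,g)$ up to a diffeomorphism fixing the boundary. Its linearization is the ray transform
$$If(\gamma)=\int f(\gamma(t))\,dt,$$
where $\gamma$ is a trajectory of $\mathcal X$ and $f$ is a quadratic form on the fibers of $T^*M$. The potential fields $\mathcal Xv$, with $v$ linear on the fibers and zero over $\partial M$, lie in its kernel.

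For Riemannian metrics the problem was posed by Michel [15] and solved for simple surfaces in [16]. In dimension at least three, Uhlmann and Vasy [22] inverted the ray transform of functions near a strictly convex boundary point. Stefanov, Uhlmann and Vasy treated tensors of rank one and two [19], and then proved local boundary rigidity and lens rigidity under a convex foliation [20]. De Hoop, Uhlmann and Zhai [5] extended the linear theory to higher rank. Related rigidity problems have been studied for magnetic systems [3, 24], Finsler metrics [13] and general Hamiltonians [8].

In sub-Riemannian geometry, Flynn proved injectivity results for the ray transform of functions on the Heisenberg group and on groups of H-type [9, 10]. These rely on the group Fourier transform. We know of no earlier interior uniqueness theorem for general smooth contact structures, for either the linear or the nonlinear problem.

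We follow the scheme of [5], which builds on [19, 22]. One averages over geodesics almost tangent to convex level sets and conjugates by an exponential weight with a large parameter. One then proves ellipticity on the kernel of the weighted divergence, first at infinite and then at finite frequencies. Our weight is the semiclassical one of Vasy [23].

In the contact case the velocities fill only a hyperplane. The averaged operator is then a singular Radon transform of the type studied in [12], and the gauge operator is not elliptic. We deal with this by a rescaling adapted to a Lagrangian subspace of $\mathcal D$, and by inversion on isotropic planes. A rapidly convergent iteration gives the nonlinear result.

Each horizontal vector is the velocity of a one-parameter family of geodesics, and one cannot require all the tangent ones to curve outwards. Let $\rho\ge0$ be a boundary defining function, and extend the structure across $\partial M$. We call $p\in\partial M$ *strictly convex* if $\mathcal D_p\ne T_p\partial M$ and every nonzero vector of $\mathcal D_p\cap T_p\partial M$ is the initial velocity of some geodesic $\gamma$ with $(\rho\circ\gamma)''(0)<0$.

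**Theorem 1.1.** *Let $(M,\mathcal D,g)$ and $(M',\mathcal D',g')$ be contact sub-Riemannian manifolds of dimension $n\ge5$, whose boundaries are identified near a point $p$ that is strictly convex for $M$. Suppose that $d_M=d_{M'}$ for all pairs of boundary points near $p$. Then there is a diffeomorphism between neighborhoods of $p$ in $M$ and $M'$ which fixes the boundary and takes $(\mathcal D,g)$ to $(\mathcal D',g')$.*

For the global result, let $M$ be a compact domain with nonempty smooth boundary in a connected contact sub-Riemannian manifold $\tilde M$ without boundary. Its *lens data* are the triples $(\xi,t,e^{t\mathcal X}\xi)$ for which both covectors lie over $\tilde M\setminus M$.

We say that $M$ satisfies the *foliation condition* if there is $x\in C^\infty(\tilde M)$ with the following property. At each $z\in M$ we have $dx|_{\mathcal D_z}\neq0$, and there is a vector $T\notin\mathcal D_z$ such that every unit speed geodesic from $z$ with $(x\circ\gamma)'(0)=0$, whose initial covector annihilates $T$, satisfies:

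- $(x\circ\gamma)''(0)>0$;
- there are $t_-<0<t_+$ with $\gamma(t_\pm)\notin M$ and $x\circ\gamma>x(z)$ on $[t_-,t_+]\setminus\{0\}$.

**Theorem 1.2.** *Let $M\subset\tilde M$ and $M'\subset\tilde M'$ be two such domains, of dimension $n\ge5$, whose closed complements are identified isometrically. If $M$ satisfies the foliation condition and the lens data agree, then the identification extends to an isometry $\tilde M\to\tilde M'$.*

Every compact domain in a Heisenberg group satisfies the foliation condition. More generally, let $\tilde M$ be a principal $\mathbb R$-bundle over a Cartan–Hadamard manifold, with a connection of nondegenerate curvature and the lifted metric. Take $T$ vertical, and let $x$ be the squared distance in the base from a point outside the projection of $M$. The geodesics in question are horizontal lifts of geodesics of the base, so the condition holds. By compactness it survives small smooth perturbations of $(\mathcal D,g)$.

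The proofs need an isotropic $2$-plane in $\mathcal D$, and they do not cover $n=3$.

## 2. Subelliptic property

The field $\mathcal X$ vanishes on the annihilator $\mathcal D^\perp$. Let $p$ be strictly convex, and consider covectors at $p$ whose velocity $a$ is tangent to $\partial M$. On these, $-\mathcal X^2\rho=q(a)+\lambda l(a)$, where $q$ is quadratic, $l$ is linear and $\lambda$ is a coordinate along $\mathcal D_p^\perp$. Convexity says that $q$ is positive definite on $\ker l$, so $q+Cl^2$ is positive definite for large $C$. Hence there is $T\notin\mathcal D_p$ such that
$$\mathcal X^2\rho<0\quad\text{on}\quad\Sigma_p=\{\xi\in T_p^*M:\ H=\tfrac12,\ \mathcal X\rho=0,\ \xi(T)=0\}.\tag{2.1}$$
Extend $T$ to a vector field. The geodesics issuing from the unit conormal of $\partial M$ give normal coordinates $(\rho,y)$ centered at $p$, in which
$$H=\tfrac12\xi_\rho^2+R,\qquad R=\tfrac12R^{jk}(\rho,y)\eta_j\eta_k.\tag{2.2}$$
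Put $x=-\rho-\beta|y|^2$, with $\beta>0$ so small that $\mathcal X^2x>0$ on $\Sigma_p$.

Write $a=(u,b)\in\mathbb R^m\times\mathbb R^m$ and $\omega(a,a')=u\cdot b'-u'\cdot b$. Let $\mathbb H=\mathbb R^{2m}\times\mathbb R$, with product
$$(\alpha,s)(\alpha',s')=(\alpha+\alpha',\,s+s'+\tfrac12\omega(\alpha,\alpha')).$$
Let $X_a$ generate right translation by $(ta,0)$, and put $X_j=X_{e_j}$. Then $[X_a,X_{a'}]=\omega(a,a')\partial_s$.

We may identify a neighborhood of $p$ with a neighborhood of $0\in\mathbb H$ so that the $X_j$ span $\mathcal D$ and $x=\alpha_{m+1}$. Indeed, the condition that the contact field with Hamiltonian $\phi$ annihilate $x$ is a linear ordinary differential equation for $\phi$, along the nonzero horizontal field $d\theta$-dual to $dx|_{\mathcal D}$. For a positive solution, $x$ descends to the local symplectic quotient by the Reeb field of $\theta/\phi$. There it extends to Darboux coordinates. In particular,
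$$X_ax=b_1,\qquad x(zz')=x(z)+x(z').$$

We use fiber coordinates $\xi=(a,\lambda)=(u,b,\lambda)$, where $X_a$ is the velocity and $\lambda=\xi(T)$. Then
$$\mathcal X=X_a+A(z;\xi)\cdot\partial_\xi,$$
where $A=(A^u,A^b,A^\lambda)$ is quadratic in $\xi$ and vanishes for $a=0$. Define
$$Q(u,\lambda)=A^b(p;u,0,\lambda),\qquad \mathcal B=\{\tfrac12<|u|<2,\ |b|<1,\ |\lambda|<\lambda_0\}.$$
The function $Q$ is affine in $\lambda$, and $Q(0,\lambda)=0$. For small $\lambda_0$,
$$Q_1>0,\qquad \partial_\lambda(u\cdot Q)\ne0\qquad\text{on }\overline{\mathcal B}.\tag{2.3}$$
The first inequality is the convexity of $x$. For the second, Hamilton's equations give $\frac d{dt}\xi(X_j)=\omega(a,e_j)\xi(\partial_s)$ up to terms quadratic in $a$. So $\partial_\lambda\dot a$ is a nonzero multiple of $g^{-1}\omega(a,\cdot)$. For $a=(u,0)$ we have $u\cdot Q=\omega(a,\dot a)$, whose $\lambda$-derivative is a nonzero multiple of $|\omega(a,\cdot)|_g^2$.

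Let $h=\varepsilon^2$. We rescale space by the automorphism
$$\Lambda_\varepsilon(\alpha',\alpha'',s)=(\varepsilon\alpha',\varepsilon^2\alpha'',\varepsilon^3s),\qquad \alpha',\alpha''\in\mathbb R^m,$$
time by $\varepsilon$, and the fibers by $(u,b,\lambda)\mapsto(u,\varepsilon b,\lambda)$. The field $\mathcal X$ becomes $X_a+A_\varepsilon\cdot\partial_\xi$, where
$$A_\varepsilon(z;\xi)=(\varepsilon A^u,A^b,\varepsilon A^\lambda)(\Lambda_\varepsilon z;u,\varepsilon b,\lambda),\qquad A_0=(0,Q,0).$$

Fix a large integer $K=K(n)$. Given $\kappa\in(0,1)$, we modify $A$ outside a small neighborhood of $p$, so that its coefficients are constant outside a compact set and within $\kappa/2$ of their values at $p$. The modified field need not be Hamiltonian. For all sufficiently small $\delta>0$, the coefficients of $A_\varepsilon-A_0$ and their left-invariant derivatives of order at most $K$ are then bounded by $\kappa$ whenever $0<\varepsilon\le\delta$.

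Write the rescaled flow from $(z,\xi)$ as $(z\Phi_t,\Xi_t)$. For $\varepsilon=0$,
$$\Phi_t=\left(tu,\ tb+\tfrac12t^2Q,\ \tfrac1{12}t^3u\cdot Q\right),\qquad \Xi_t=(u,b+tQ,\lambda).\tag{2.4}$$
Let $\psi\in C_c^\infty((-1,1))$ equal $1$ on $[-\frac12,\frac12]$, and let $\chi\in C_c^\infty(\mathcal B)$. For $F(z;\xi)$ quadratic and $v(z;\xi)$ linear in $\xi$, define
$$J_\varepsilon F(z,\xi)=\int\psi(\varepsilon t/\delta)\,e^{-x(\Phi_t)}F(z\Phi_t;\Xi_t)\,dt,\qquad N_\varepsilon^\chi F=\int\chi\, J_\varepsilon F\,d\xi,$$
$$D_\varepsilon v=(X_a-b_1+A_\varepsilon\cdot\partial_\xi)v.$$
These are the ray transform, its average and the gauge operator, conjugated by the weight $e^{x/h}$ and rescaled. Their principal parts are
$$N_\flat^\chi F(z)=\iint\chi(\xi)\psi_\flat(t)F(z\cdot(ta,0);\xi)\,dt\,d\xi,\qquad D_\flat v=X_av.$$
Here $\psi_\flat\in C_c^\infty(\mathbb R)$ is even and nonnegative, with $\psi_\flat(0)=1$ and $\hat\psi_\flat\ge0$.

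Norms and adjoints of polynomials in $\xi$ refer to their coefficients. Let $\mathcal L=-\sum X_j^2$, and let $S^\sigma$ be the space with norm $\|F\|_\sigma=\|(1+\mathcal L)^{\sigma/2}F\|_{L^2}$. For integers $\sigma\ge0$, this norm is equivalent to the sum of the $L^2$ norms of the horizontal derivatives of order at most $\sigma$. The operator $e^{-\mathcal L}$ is right convolution by a Schwartz function; see [11]. We use two further known results.

**(A)** *Rockland's theorem* ([17]; see [2, 4] for parametrices and systems). Let $\mathcal P$ be a matrix of homogeneous polynomials of degree $k$ in the $X_j$. Suppose $\pi(\mathcal P)$ is injective on smooth vectors for every nontrivial irreducible unitary representation $\pi$ of $\mathbb H$. Then, for all real $\sigma,\sigma'$,
$$\|F\|_{\sigma+k}\le C(\|\mathcal PF\|_\sigma+\|F\|_{\sigma'}).$$

**(B)** *Averages over hypersurfaces* ([21, Chapter XI]). Consider an operator that integrates over the hypersurfaces $\{z':\phi(z,z')=0\}\subset\mathbb R^n$ against a smooth density, compactly supported in $(z,z')$. If
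$$\det\begin{pmatrix}0&\phi_{z'}\\ \phi_z&\phi_{zz'}\end{pmatrix}\neq0,$$
then it maps $H^\sigma$ to $H^{\sigma+(n-1)/2}$. For $|\sigma|\le2$ the bounds are uniform under $C^K$-small perturbations.

**Proposition 2.1.** *Let $\chi\in C_c^\infty(\mathcal B)$ and $\tau>0$. If $\kappa$ is small enough, then for all small $\varepsilon>0$,*
$$x(\Phi_t)\ge ct^2-C\qquad(\xi\in\mathcal B,\ |\varepsilon t|\le\delta),\tag{2.5}$$
$$\|(N^\chi_\varepsilon-N^\chi_0)F\|_{1/2}\le\tau\|F\|_{-1/2},\tag{2.6}$$
$$\|N^\chi_\varepsilon D_\varepsilon v\|_1\le Ce^{-c\delta^2/h}\|v\|_0\qquad(v\in S^1).\tag{2.7}$$
*Moreover,*
$$\|(N^\chi_0-N^\chi_\flat)F\|_{1/2}\le\tau\|F\|_{-1/2}+C_\tau\|F\|_{-1}.\tag{2.8}$$

*Proof.* We split the time integrals into dyadic pieces $|t|\sim r$.

*Short times.* Conjugate a piece by a left translation and by the dilation $(\alpha,s)\mapsto(r\alpha,r^2s)$, and rescale time by $r$. It becomes $r$ times an operator of the same form, with $|t|\sim1$. On bounded sets, its flow and amplitude differ by $O(r)$ in $C^K$ from those of the straight lines $z\cdot(ta,0)$. This is uniform in the translation and in $\varepsilon$.

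For fixed $t$ and $\lambda$, the integral in $a$ is an average over a hypersurface. For straight lines this hypersurface is $s'-s-\frac12\omega(\alpha,\alpha')=0$, and the determinant in (B) is $\pm\det(\omega/2)\ne0$. So there is $r_0>0$, independent of $\kappa$, such that the rescaled pieces with $r\le r_0$ gain $m\ge2$ derivatives locally, with uniform bounds.

Suppose the flows and amplitudes of two rescaled pieces differ by $O(\nu)$. The maps $z\mapsto z\Phi_t$ are close to affine diffeomorphisms. By the mean value theorem, the difference of the two pieces is $O(\nu)$ from $H^1$ to $L^2$. The same argument for the adjoints shows that it is $O(\nu)$ from $L^2$ to $H^{-1}$. Interpolation with the gain of two derivatives gives the bound $O(\nu^{1/3})$ from $H^{-1}$ to $L^2$ and from $L^2$ to $H^1$.

Sum over a cover of $\mathbb H$ by left translates of a ball with bounded overlap, and undo the dilation. The factor $r$ pays for one horizontal derivative. The original difference is therefore $O(\nu^{1/3})$ as a map $S^{-1}\to S^0$ and as a map $S^0\to S^1$, hence also $S^{-1/2}\to S^{1/2}$.

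We have $\nu=\kappa r$ for $N_\varepsilon^\chi-N_0^\chi$, and $\nu=r$ for $N_0^\chi-N_\flat^\chi$. Both bounds are summable over dyadic $r\le r_0$. Note also that each individual short piece, and each piece of $N^\chi_\flat$, maps $S^{-1}$ to $S^1$.

*Long times.* By (2.3) and (2.4), for $\varepsilon=0$ and $t\ne0$ the map $\xi\mapsto\Phi_t$ is an embedding of $\overline{\mathcal B}$. For small $\kappa$ this remains true when $r_0/2\le|t|\le1$ and $\varepsilon\le\delta$. For $1\le|t|\le\delta/\varepsilon$ we use the scaling identity
$$\Phi^{\varepsilon}_t(z;u,b,\lambda)=\Lambda_{|t|}\,\Phi^{\varepsilon|t|}_{\operatorname{sgn}t}\big(\Lambda_{|t|}^{-1}z;\,u,b/|t|,\lambda\big).$$
It gives $x(\Phi_t)=tb_1+t^2(\frac12Q_1+O(\kappa))$, which proves (2.5). It also shows that $\xi\mapsto\Phi_t$ is an embedding, and that this map and its inverse have polynomially bounded derivatives. The same scaling gives polynomial bounds for $\Xi_t$. Here derivatives in $z$ are left-invariant.

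Change variables from $\xi$ to $\zeta=\Phi_t$. The contribution of time $t$ becomes $\int k_t(z,\zeta)F(z\zeta)\,d\zeta$, where $k_t$ is supported in $|\zeta|\le C\langle t\rangle^3$ and has derivatives up to order four bounded by $Ce^{-ct^2}$. By integration by parts and Minkowski's inequality, this operator is $O(e^{-c't^2})$ from $S^{-1}$ to $S^1$. On bounded time intervals, $k_t$ tends in $C^4$ to the kernel for $\varepsilon=0$, as $\kappa$ and $\varepsilon/\delta$ tend to zero.

Together with the short time bounds this gives (2.6). It also gives (2.8), on separating the pieces with very small $r$ from the rest. Finally,
$$e^{-x(\Phi_t)}(D_\varepsilon v)(z\Phi_t;\Xi_t)=\partial_t\big[e^{-x(\Phi_t)}v(z\Phi_t;\Xi_t)\big].$$
Integration by parts in $t$ leaves only the times $|t|\ge\delta/(2\varepsilon)$, and (2.7) follows. ∎

**Lemma 2.2.** *For $v\in S^1$ we have $\|v\|_1\le C\|D_0v\|_0$.*

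*Proof.* We have $D_0v(\xi)=(X_a-b_1)v(\xi)+v(0,Q(u,\lambda),0)$. Since $X_a$ is skew-adjoint, $X_a-b_1$ is bounded below on $L^2$ when $b_1\neq0$. Taking $u=0$, where $Q=0$, bounds the $b$ and $\lambda$ coefficients of $v$ in $L^2$. Taking general $u$ then bounds the other coefficients.

In a nontrivial irreducible representation, $\pi(X_a)$ is injective for almost every $a$. So (A) applies to $D_\flat$. As $D_0-D_\flat$ has order zero, the lemma follows. ∎

Write $F=F_2(a)+\lambda F_1(a)+\lambda^2F_0$, with $F_k$ homogeneous of degree $k$. If $\omega(a,a')=0$, then $X_a$ and $X_{a'}$ commute, and we define
$$W_{a,a'}F_0=F_0,\qquad W_{a,a'}F_1=X_{a'}F_1(a)-X_aF_1(a'),$$
$$W_{a,a'}F_2=X_{a'}^2F_2(a)-2X_aX_{a'}F_2(a,a')+X_a^2F_2(a').$$
Here $F_2(\cdot,\cdot)$ is the polarization of $F_2$. These are the Saint-Venant operators of the isotropic plane spanned by $a,a'$. Eastwood and Goldschmidt [6] use a related reduction on complex projective space. For the linearity argument in the next proof, compare [7].

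**Lemma 2.3.** *Let $k\in\{1,2\}$, let $\pi$ be a nontrivial irreducible unitary representation, and let the coefficients of $F_k$ be smooth vectors. If $\pi(W_{a,a'})F_k=0$ whenever $\omega(a,a')=0$, then $F_k(a)=\pi(X_a)v(a)$. Here $v$ is a homogeneous polynomial of degree $k-1$ whose coefficients are smooth vectors.*

*Proof.* First let $\pi(X_a)=i\zeta\cdot a$ with $\zeta\ne0$. For a dense set of $a\in\zeta^\perp$ there is $a'$ with $\omega(a,a')=0$ and $\zeta\cdot a'\neq0$. So $F_k$ vanishes on $\zeta^\perp$, and is divisible by $\zeta\cdot a$.

Otherwise $\pi$ is a Schrödinger representation. Given an independent isotropic pair $a,a'$, we may realize the smooth vectors as $\mathscr S(\mathbb R^m)$, with $\pi(X_a)=i\zeta_1$ and $\pi(X_{a'})=i\zeta_2$. The hypothesis shows that $F_k(a)$ vanishes on $\zeta_1=0$. Thus $F_k(a)=\pi(X_a)v(a)$ for a unique smooth vector $v(a)$, homogeneous of degree $k-1$ in $a$.

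Substituting back gives $v(a)=v(a')$ if $k=1$. Any two vectors have a common nonzero $\omega$-orthogonal vector, so $v$ is constant.

If $k=2$, substitution gives $2F_2(a,a')=i\zeta_2v(a)+i\zeta_1v(a')$. Hence
$$e(a,a'):=v(a+a')-v(a)-v(a')=0\qquad\text{when }\omega(a,a')=0.$$
If $\omega(a,a')\neq0$, choose $c,c'$ in the symplectic complement of their span with $\omega(c,c')=-\omega(a,a')$. Both $(a+c,a'+c')$ and $(a+a',c+c')$ are isotropic pairs. Expanding $v(a+a'+c+c')$ in these two ways gives $e(a,a')+e(c,c')=0$. Replacing $(c,c')$ by $(-c,-c')$ gives $e(a,a')-e(c,c')=0$. So $e=0$, and $v$ is linear. ∎

The next lemma replaces ellipticity at fiber infinity.

**Lemma 2.4.** *There are finitely many $\chi_l\in C_c^\infty(\mathcal B)$ such that every $F\in L^2$ with $D_0^*F=0$ satisfies*
$$\|F\|_{-1/2}\le C\sum_l\|N_0^{\chi_l}F\|_{1/2}+C\|F\|_{-1}.$$

*Proof.* Choose $\chi\ge0$ equal to $1$ near $\{|u|=1,\ b=0,\ \lambda=0\}$, and let the $\chi_l$ be its products with the quadratic monomials. Pairing $N_\flat^{\chi_l}F$ with the corresponding coefficient of $F$ and summing gives
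$$\mathcal Q(F):=\int\chi(\xi)\big\langle\hat\psi_\flat(iX_a)F(\cdot;\xi),F(\cdot;\xi)\big\rangle\,d\xi\le\|F\|_{-1/2}\sum_l\|N_\flat^{\chi_l}F\|_{1/2}.\tag{2.9}$$
The integrand is nonnegative.

Let $\mathcal A$ be a thin annulus about the unit circle in the plane spanned by $e_1,e_2$. This plane lies in $\{b=0\}$ because $m\ge2$. The unitary group $U(m)$ preserves $\omega$ and is transitive on spheres. Integration in $\lambda$ separates the $F_k$. So for a small neighborhood $\mathcal O$ of the identity in $U(m)$,
$$\mathcal Q(F)\ge c\sum_k\int_{\mathcal O}\int_{\mathcal A}\big\langle\hat\psi_\flat(iX_{Ua})F_k(Ua),F_k(Ua)\big\rangle\,da\,dU.$$

For a homogeneous polynomial $P$ of degree $k$ on $\mathbb R^2$ and $\zeta\in\mathbb R^2$, we have
$$\int_{\mathcal A}\hat\psi_\flat(\zeta\cdot a)|P(a)|^2\,da\ge c\langle\zeta\rangle^{-1-2k}|P(\zeta_2,-\zeta_1)|^2.\tag{2.10}$$
To see this, restrict to the directions whose slope relative to $\zeta^\perp$ is at most $c\langle\zeta\rangle^{-1}$. There $\hat\psi_\flat$ is bounded below. The mean square of a polynomial of degree at most two on any interval controls its squared value at the center, which gives (2.10).

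Apply (2.10) in the joint spectral representation of $iX_{Ue_1}$ and $iX_{Ue_2}$. The operator $\langle\zeta\rangle^4=(1-X_{Ue_1}^2-X_{Ue_2}^2)^2$ maps $S^4$ to $L^2$. By interpolation and duality, $\|G\|_{-\sigma}\le C\|\langle\zeta\rangle^{-\sigma}G\|_0$ for $0\le\sigma\le4$. Therefore
$$\mathcal Q(F)\ge c\sum_k\int_{\mathcal O}\|W_{Ue_1,Ue_2}F_k\|_{-k-1/2}^2\,dU.$$

For each $k$, write $W_{Ue_1,Ue_2}=\sum_ic_i(U)W^{(i)}$, with finitely many linearly independent real analytic functions $c_i$. Since $U(m)$ is connected, they are independent on $\mathcal O$. So the last integral controls each $\|W^{(i)}F_k\|_{-k-1/2}^2$.

Now (A) applies to the system $(W^{(i)},D_\flat^*)$ on $F_1$, and to the system $(W^{(i)},X_jD_\flat^*)$ on $F_2$. Indeed, $U(m)$ is transitive on isotropic planes. By Lemma 2.3, a smooth vector in the kernel of either system is both in the range of $\pi(D_\flat)$ and orthogonal to that range.

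The hypothesis $D_0^*F=0$ gives $\|D_\flat^*F\|_{-3/2}\le C\|F\|_{-1}$. We conclude that
$$\|F\|_{-1/2}^2\le C\mathcal Q(F)+C\|F\|_{-1}^2.$$
Combine this with (2.9) and (2.8). ∎

The analogue of ellipticity at finite points is a Liouville theorem. Call a smooth function *slowly increasing* if all its derivatives grow at most polynomially.

**Lemma 2.5.** *Suppose that $F$ is slowly increasing, that $J_0F=0$ on $\mathbb H\times\mathcal B$, and that $D_0^*F=0$. Then $F=0$.*

*Proof.* Put
$$w(z,\xi)=\int_{-\infty}^0e^{-x(\Phi_t)}F(z\Phi_t;\Xi_t)\,dt.$$
Then $w$ is slowly increasing in $z$, and
$$(X_a-b_1+Q\cdot\partial_b)w=F.\tag{2.11}$$
For $c\in\mathbb R^m$ with $c_1=1$, let $\partial_c=c\cdot\partial_b$ and $P_c=X_{(0,c)}-1$. The operator $P_c$ is invertible on slowly increasing functions. If $\partial_c^2w=0$, then applying $\partial_c^2$ and $\partial_c$ to (2.11) gives
$$w=P_c^{-1}\Big(\partial_cF-\tfrac12(X_a-b_1)P_c^{-1}\partial_c^2F\Big).\tag{2.12}$$

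Fix $(z,\xi)$ with $u$ not parallel to $e_1$, and choose $c$ with $c_1=1$ and $c\cdot u=0$. We claim that $\partial_c^2w=0$. Put $E_r=(0,rc,0)\in\mathbb H$. By (2.4), $E_r$ commutes with $\Phi_t$, and replacing $b$ by $b+\sigma c$ replaces $\Phi_t$ by $\Phi_tE_{\sigma t}$. Write
$$e^{-x(\Phi_t)-r}F\big(z\Phi_tE_r;\,\Xi_t+(0,\sigma c,0)\big)=\sum_{k=0}^2\sigma^kG_k(t,r).$$
The hypothesis gives $\int\sum_k\sigma^kG_k(t,r+\sigma t)\,dt=0$ for all $r$ and all small $\sigma$.

Each derivative of $G_k$ is bounded by a Gaussian in $t$, times $e^{-r}$, times a polynomial in $r$. The operator $\partial_r$ is invertible on this class of functions. Set
$$v_1=\partial_r^{-1}G_2,\qquad v_0=\partial_r^{-1}(G_1-\partial_tv_1),\qquad G=G_0-\partial_tv_0.$$
Then $\sum\sigma^kG_k=(\partial_t+\sigma\partial_r)(v_0+\sigma v_1)+G$, so $\int G(t,r+\sigma t)\,dt=0$. Differentiating at $\sigma=0$ and inverting powers of $\partial_r$, we find that all $t$-moments of $G$ vanish. Gaussian decay gives $G=0$. Hence
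$$w(z,\xi+(0,\sigma c,0))=v_0(0,0)+\sigma v_1(0,0),$$
which proves the claim.

By (2.12), $w$ is affine in $b$ for these $u$. We may therefore use (2.12) again, now with the fixed vector $c=e_1$. It shows that $w$ agrees, on an open set of $\xi$, with a slowly increasing $v$ that is linear in $\xi$. Thus $F=D_0v$ and $D_0^*D_0v=0$.

Let $\phi=\exp(-\nu(1+|\alpha|^4+s^2)^{1/4})$, so that $|X_j\phi|\le C\nu\phi$. From $\langle D_0v,D_0(\phi^2v)\rangle=0$ we get $\|D_0(\phi v)\|_0\le C\nu\|\phi v\|_0$. For small $\nu>0$, Lemma 2.2 gives $v=0$. ∎

**Proposition 2.6.** *There are finitely many $\chi_l\in C_c^\infty(\mathcal B)$ such that, if $\kappa$ is small enough, then for all small $\varepsilon$ and all $F\in L^2$ with $D_0^*F=0$,*
$$\|F\|_{-1/2}\le C\sum_l\|N_\varepsilon^{\chi_l}F\|_{1/2}.$$

*Proof.* By (2.6) it suffices to treat $\varepsilon=0$. Extend the list in Lemma 2.4 to a dense sequence in $C_c^\infty(\mathcal B)$. If no finite list works, there are $F^j\in L^2$ with
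$$D_0^*F^j=0,\qquad \|F^j\|_{-1/2}=1,\qquad \sum_{l\le j}\|N_0^{\chi_l}F^j\|_{1/2}\le1/j.$$
By Lemma 2.4, $\|F^j\|_{-1}$ is bounded below for large $j$. By the spectral theorem, so is the $L^2$ norm of $G^j=e^{-\mathcal L}F^j$.

Write $F^j=F^{j,0}+\sum_{i\geq1}X_iF^{j,i}$ with all $F^{j,i}$ bounded in $L^2$. The functions
$$g_j=\sum_i|F^{j,i}|^2+j^2\sum_{l\le j}|N_0^{\chi_l}F^j|^2$$
are bounded in $L^1$. Integration in $z$ shows that there are points $z_j$ with
$$0<\int g_j(z_j\zeta)\langle\zeta\rangle^{-n-1}d\zeta\le C|G^j(z_j)|^2.$$
Translate on the left by $z_j$, divide by $|G^j(z_j)|$, and take weak limits of the $F^{j,i}$ in $L^2(\langle\zeta\rangle^{-n-1}d\zeta)$. We obtain a tempered distribution $F$ with $|e^{-\mathcal L}F(0)|=1$.

The operators $D_0^*$ and $N_0^{\chi_l}$ are left-invariant and continuous on tempered distributions, so they annihilate $F$. A suitable left convolution of $F$ with a test function is nonzero and satisfies the hypotheses of Lemma 2.5. This is a contradiction. ∎

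## 3. Proofs of the main results

We first arrange the gauge condition of Proposition 2.6. From now on $\kappa$ is fixed and small.

**Lemma 3.1.** *For small $\varepsilon$, every $F\in C_c^\infty$ can be written as $F=D_\varepsilon v+E$, where $\|v\|_1\le C\|F\|_0$ and*
$$\|E\|_{-1/2}\le C\sum_l\|N_\varepsilon^{\chi_l}F\|_1+Ce^{-c\delta^2/h}\|F\|_0.$$

*Proof.* By Lemma 2.2 and the Lax–Milgram theorem, $D_0^*D_0:S^1\to S^{-1}$ is invertible. The difference $D_\varepsilon-D_0$ is a multiplication operator of size $O(\kappa)$, so $D_0^*D_\varepsilon$ is uniformly invertible. Take $v=(D_0^*D_\varepsilon)^{-1}D_0^*F$. Then $E\in L^2$ and $D_0^*E=0$. Apply Proposition 2.6 to $E$ and use (2.7). ∎

We return to the original variables. Put $\mathcal B_\varepsilon=\{(u,\varepsilon b,\lambda):(u,b,\lambda)\in\mathcal B\}$, and use the modified field to define
$$If(z,\xi)=\int\psi(t/\delta)f(e^{t\mathcal X}(z,\xi))\,dt.$$
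Euclidean Sobolev norms will refer to the coordinates $(x,y)$.

**Lemma 3.2.** *There is $L$ such that the following holds for all sufficiently small $c_0>0$. If $f(\rho,y,\eta)$ is smooth, quadratic in $\eta$, and supported in $\{\rho\ge0,\ x\ge-2c_0\}$, then for small $h$*
$$\|e^{x/h}f\|_{H^{-3}}\le Ch^{-L}\Big(\sup_{z,\ \xi\in\mathcal B_\varepsilon}e^{x(z)/h}\big(|If|+|\nabla_zIf|\big)+e^{-c_0/h}\|f\|_\infty\Big).\tag{3.1}$$

*Proof.* Apply Lemma 3.1 to $F(z;\xi)=e^{x(z)}f(\Lambda_\varepsilon z;u,\varepsilon b,\lambda)$. Then $J_\varepsilon F$ is the rescaling of $\varepsilon^{-1}e^{x/h}If$. Undoing the rescaling costs only powers of $h$. On a fixed neighborhood of $p$ where $A$ is unmodified, we obtain
$$f=\mathcal X(V^0\xi_\rho+V^k\eta_k)+e.$$
Here $\|e^{x/h}V\|_{L^2}\le Ch^{-L}\|f\|_\infty$, and $\|e^{x/h}e\|_{H^{-1}}$ is bounded by the right side of (3.1).

Since $f$ does not contain $\xi_\rho$, (2.2) gives
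$$\partial_\rho V^0=-e^{00},\qquad \partial_\rho V^k=-R^{jk}\partial_{y^j}V^0-e^{0k},\tag{3.2}$$
where $e^{00}$ and $e^{0k}$ are the coefficients of $\xi_\rho^2$ and $\xi_\rho\eta_k$ in $e$. In the coordinates $(x,y)$ we have $\partial_\rho=-\partial_x$. The function $\tilde V=e^{x/h}V$ satisfies, as a distribution,
$$\tilde V(x,y)=e^{-\delta_1/h}\tilde V(x+\delta_1,y)+\int_0^{\delta_1}e^{-t/h}\,(e^{x/h}\partial_\rho V)(x+t,y)\,dt.$$

Take $\delta_1$ small, and let $U_j=\{|y|<\delta_1,\ -\delta_1<x<(j+1)\delta_1\}$. Take $c_0\le\min(\delta_1,c\delta^2)$ so small that $\{\rho\ge0,\ x\ge-2c_0\}\Subset U_0$.

The first equation of (3.2), used on $U_2$, bounds $\tilde V^0$ in $H^{-1}(U_1)$ by the right side of (3.1). After increasing $L$, the second equation gives the same bound for $\tilde V^k$ in $H^{-2}(U_0)$. Substitution in the decomposition of $f$ proves (3.1). ∎

We now pass to the nonlinear problem. Interpolation absorbs the loss of derivatives, as in [18]. The exponential weight is handled by an iteration on shrinking layers.

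**Proposition 3.3.** *Assume (2.1) and (2.2). Let $H'=H+f$ near $p$, where $f(\rho,y,\eta)$ is smooth, quadratic in $\eta$, and zero for $\rho\le0$. Let $\mathcal X'$ be the Hamilton field of $H'$. Suppose that $\Sigma_p$ has a conic neighborhood $\mathcal V$ such that every trajectory $\gamma:[t_0,t_1]\to\mathcal V$ of $\mathcal X$ with both ends in $\{\rho<0\}$ satisfies*
$$e^{(t_1-t_0)\mathcal X'}\gamma(t_0)=\gamma(t_1).$$
*Then $f=0$ near $p$.*

*Proof.* Choose $\lambda_0$ so small that the covectors $(p;u,0,\lambda)$ with $(u,0,\lambda)\in\overline{\mathcal B}$ lie in the interior of $\mathcal V$. Then choose $\kappa$, $\delta$ and $c_0$, in this order, sufficiently small. Multiply $f$ by a function of $x$ equal to $1$ for $x\ge-c_0$ and to $0$ for $x\le-2c_0$. For this cut-off field set
$$\mathfrak m(s)=\|f\|_{H^{-3}(\{x>-s\})}.$$
This function is nondecreasing, vanishes for $s\le0$, and is $O(s^\infty)$ as $s\to0^+$. Interpolation on half-spaces gives, for every $\vartheta\in(0,1)$,
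$$\|f\|_{C^2(\{x\ge-s\})}\le C_\vartheta\,\mathfrak m(s)^\vartheta.\tag{3.3}$$

Consider the trajectory $\gamma(t)$, $|t|\le\delta$, through $(z,\xi)$, where $\xi\in\mathcal B_\varepsilon$ and $x(z)=-s\ge-\frac34c_0$. By (2.5),
$$x(\gamma(t))\ge-s-Ch+ct^2.$$
If $\gamma$ meets the support of $f$, it is a trajectory of the unmodified field and lies in $\mathcal V$. Both cutoffs equal $1$ where it meets $\{\rho\ge0\}$, and its ends lie in $\{\rho<0\}$.

Let $\mu$ be the maximum along $\gamma$ of the derivatives of $f$ of order at most two. In canonical coordinates write $\gamma=(z,\xi)$, and let $(z+\hat z,\xi+\hat\xi)$ be the trajectory of $\mathcal X'$ that agrees with $\gamma$ at $t=-\delta$. Gronwall's inequality gives $(\hat z,\hat\xi)=O(\mu)$. Conservation of energy gives
$$H_z\hat z+H_\xi\hat\xi=-f(\gamma)+O(\mu^2).$$
By Hamilton's equations and homogeneity,
$$\frac d{dt}(\xi\cdot\hat z)=H_z\hat z+H_\xi\hat\xi+2f(\gamma)+O(\mu^2)=f(\gamma)+O(\mu^2).$$
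As $\hat z(\pm\delta)=0$, we conclude from (3.3) that $|If(z,\xi)|\le C\,\mathfrak m(s+Ch)^{2\vartheta}$.

All derivatives of $If$ are bounded. Interpolate on a ball of radius $h$ in $z$, and take $\vartheta$ close to $1$. For $s\le c_0/2$ this gives
$$|If|+|\nabla_zIf|\le Ch^{-1}\mathfrak m(s+C'h)^{3/2}.\tag{3.4}$$

For $0<s_1\le c_0/2$ put $\mathfrak W=\sup_{s\le s_1}e^{-s/h}\mathfrak m(s)$. Multiplication by $e^{-(x+s)/h}$ has norm $O(h^{-3})$ on $H_0^3(\{x>-s\})$. Hence $\mathfrak W\le Ch^{-3}\|e^{x/h}f\|_{H^{-3}}$.

In (3.1), use (3.4) where $s+C'h\le s_1$, and the boundedness of $If$ and $\nabla_zIf$ elsewhere. With a larger $L$,
$$\mathfrak W\le Ch^{-L}\big(\mathfrak m(s_1)^{1/2}\mathfrak W+e^{-s_1/h}\big),\qquad 0<h\le h_0,$$
where $C$ and $h_0$ do not depend on $s_1$.

Suppose $\mathfrak m(s_1)$ is positive and small. Choose $h$ so that $Ch^{-L}\mathfrak m(s_1)^{1/2}=\frac12$. Then $\mathfrak W\le\mathfrak m(s_1)^{-1/2}e^{-s_1/h}$. For $s_2=s_1-2h\log(1/\mathfrak m(s_1))$ we obtain
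$$\mathfrak m(s_2)\le\mathfrak m(s_1)^{3/2},\qquad s_1-s_2\le\mathfrak m(s_1)^{1/(3L)}.$$
Repeat this step, stopping if $\mathfrak m$ vanishes. The values $\mathfrak m(s_j)$ tend to zero, and the total loss of depth is at most $2\,\mathfrak m(s_1)^{1/(3L)}$. Since $\mathfrak m(s)=O(s^\infty)$, this loss is less than $s_1/2$ for small $s_1$. Therefore $\mathfrak m(s_1/2)=0$. ∎

It remains to obtain the hypotheses of Proposition 3.3 from boundary distances. The Riemannian version of the jet determination below is in [14].

We use three standard facts about contact structures [1]. Shortest curves in the interior are geodesics. Each nonconstant geodesic has a unique covector lift. The endpoint map is a submersion at every nonconstant horizontal curve. Note also that $|\dot\lambda|\le C(1+|\lambda|)$ at unit speed, so lifts stay bounded for finite times over compact sets.

**Lemma 3.4.** *Under the hypotheses of Theorem 1.1, $\mathcal D'_p\neq T_p\partial M$. Identify $M$ and $M'$ near $p$ by their normal coordinates. For inward unit covectors near $\Sigma_p$, the two flows first return to the boundary at the same time and with the same covector. Moreover, $H'-H$ vanishes to infinite order at $\rho=0$ near $p$.*

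*Proof.* *The structure on the boundary.* A smooth curve in $\partial M$ is $1$-Lipschitz for $d_M$ exactly when it is horizontal with speed at most one. The same holds for $M'$. So $\mathcal D\cap T\partial M\subset\mathcal D'$ near $p$, and the pullbacks of the contact forms to $\partial M$ satisfy $\theta'=\phi\theta$.

If $\phi(p)=0$, then $d\theta'=d\phi\wedge\theta$ would have rank at most two on $T_p\partial M=\mathcal D'_p$. This is impossible, since $m\ge2$. By symmetry, the induced distributions and norms on the boundary agree. Thus $H'=H$ at $\rho=0$.

*The return maps.* Let $(\xi_\rho,\eta)$, with $\xi_\rho=\nu>0$, be a unit covector at $y\in\partial M$ near $\Sigma_p$. By (2.1), its geodesic returns transversally to a point $q$ at a time $\ell\le C\nu$.

Solve $H(d\varphi)=\frac12$ on a fixed neighborhood of $p$, with $d\varphi(y)=(\nu,\eta)$. Then $\varphi(q)-\varphi(y)=\ell$, and $\varphi$ is $1$-Lipschitz for $d_M$ near $p$. In particular $d_{M'}(y,q)=d_M(y,q)=\ell$. By local compactness there is a unit speed shortest curve $\sigma:[0,\ell]\to M'$ from $y$ to $q$.

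Write $\sigma(t)=(\rho(t),y(t))$. Since $R(0,y,\eta)<\frac12$, we have $\varphi(0,y(t))-\varphi(y)\le(1-c)t$ for some $c>0$ and all small $t$. On the other hand,
$$\varphi(q)-\varphi(0,y(t))\le d_{M'}((0,y(t)),q)\le\rho(t)+\ell-t.$$
Hence $\rho(t)\ge ct$. So $\sigma$ enters the interior transversally, and is a geodesic until its first return time $\ell'\le\ell$.

A short initial segment of $\sigma$ minimizes the sum of its length and the value of $\varphi$ at its initial point, among nearby horizontal curves from $\partial M$ with the same final point. The submersion property supplies smooth variations moving the initial point in any boundary direction. They stay in $M'$ by transversality. The first variation formula therefore shows that $\sigma$ has initial covector $(\nu,\eta)$.

Since $\ell'\le C\nu$, Taylor's formula gives $\rho''\le-2/C$ somewhere on $[0,\ell']$. Letting $\nu\to0$, we find $(\mathcal X')^2\rho<0$ on $\Sigma_p$. We may now interchange the two manifolds and conclude that $\ell'=\ell$. Thus both geodesics end at $q$. The same first variation argument at $q$ identifies their final covectors.

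*The jets.* Suppose that $H'-H=\rho^jf_j(y,\eta)+O(\rho^{j+1})$, with $j\ge1$. Fix $(y,\eta)$ near $\Sigma_p$ with $R(0,y,\eta)=\frac12$, and put $k=\partial_\rho R(0,y,\eta)>0$. Start both flows with covector $(\nu,\sqrt{1-\nu^2}\,\eta)$.

For $H$, the function $Y(t)=\nu^{-2}\rho(\nu t)$ tends to $Y_0(t)=t-\frac12kt^2$ as $\nu\to0$. If $j=1$, the limit for $H'$ has $k+f_1$ in place of $k$. Equality of the return times gives $f_1=0$.

If $j\ge2$, Gronwall's inequality for the rescaled Hamilton equations shows that the difference $\hat Y$ of the two functions $Y$ satisfies
$$\hat Y''=-j\nu^{2j-2}f_j(y,\eta)\,Y_0^{j-1}+O(\nu^{2j-1}),\qquad \hat Y(0)=\hat Y'(0)=0.$$
Equality of the return times gives
$$f_j(y,\eta)\int_0^{2/k}\Big(\frac2k-t\Big)Y_0(t)^{j-1}\,dt=0.$$
The integral is positive. For each $y$ near $p$, the quadratic form $f_j(y,\cdot)$ therefore vanishes on an open cone, and hence identically. Induction on $j$ completes the proof. ∎

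*Proof of Theorem 1.1.* Work in normal coordinates. By Lemma 3.4, $f=H'-H$ extends smoothly by zero to $\rho<0$. By (2.2), it does not contain $\xi_\rho$.

In a small conic neighborhood of $\Sigma_p$ we have $\mathcal X^2\rho<0$, so each trajectory meets $\{\rho>0\}$ in at most one interval. The equality of the return maps, together with homogeneity, gives the hypothesis of Proposition 3.3. Hence $H'=H$ near $p$, and the identification by normal coordinates is the required isometry. ∎

*Proof of Theorem 1.2.* Let $x$ be the function in the foliation condition, and put
$$\Omega_s=\{x>s\}\cup(\tilde M\setminus M).$$
Suppose $\Psi:\Omega_s\to\tilde M'$ is a local isometry equal to the identity outside $M$. Each $z\in M\cap\Omega_s$ lies on a geodesic in $\Omega_s$ that comes from outside $M$. Since $\Psi$ intertwines the flows, $\Psi$ is unique. Also $\Psi(z)\in M'$, since otherwise the lens data would give $z=\Psi(z)\notin M$.

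Such a map exists for large $s$. Let $s$ now be the infimum of the values for which it exists, and suppose that $s$ is finite. By uniqueness, $\Psi$ is defined on $\Omega_s$.

Near the compact set $M\cap\{x=s\}$, take normal coordinates for the level set, with $\rho<0$ on $\{x>s\}$. Extend $\Psi|_{\{\rho<0\}}$ to a smooth map $\hat\Psi$ across $\rho=0$ by continuing the images of the normal geodesics. This is possible because those images remain in a compact set.

Let $p\in M\cap\{x=s\}$. By continuity, $d\hat\Psi$ maps $\mathcal D_p$ isometrically onto $\mathcal D'_{\hat\Psi(p)}$. On $\rho\le0$ we have $\hat\Psi^*\theta'=\phi\theta$, and so $\hat\Psi^*d\theta'=\phi\,d\theta$ on $\mathcal D$. Nondegeneracy forces $\phi(p)\neq0$, so $\hat\Psi$ is a diffeomorphism near $p$. By construction, $\hat\Psi^*H'$ has the form (2.2) and equals $H$ for $\rho\le0$.

The foliation condition gives (2.1). Consider a short trajectory near $\Sigma_p$ with both ends in $\{\rho<0\}$. By convexity near $p$ and compactness of $\Sigma_p$, it continues in both directions within $\{x>s\}$ until it leaves $M$. The map $\Psi$ takes these two continuations to trajectories of $H'$. Equality of the lens data says that they belong to a single trajectory, with the same time parameter. This is the hypothesis of Proposition 3.3. Thus $\hat\Psi$ is a local isometry near $M\cap\{x=s\}$.

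If $z\notin M$ is close to $p$, a geodesic close to one in the foliation condition joins $z$ to $\{x>s\}\setminus M$. It stays where $\hat\Psi$ or $\Psi|_{\{x>s\}}$ is defined and isometric. The lens data then give $\hat\Psi(z)=z$. So $\hat\Psi$ and $\Psi$ combine to a local isometry on $\Omega_{s'}$ for some $s'<s$, which is a contradiction.

We have obtained a local isometry $\Psi:\tilde M\to\tilde M'$ that is the identity outside $M$ and maps $M$ into $M'$. It is proper, and hence a covering. Points outside $M'$ have exactly one preimage, so $\Psi$ is a diffeomorphism. ∎
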